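# Almost all coverings of a closed surface are standard, and the Borsuk–Ulam problem for non-cyclic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $g\ge 12$. We prove that, as $n\to\infty$, almost every degree $n$ covering of the closed orientable surface of genus $g$ is topologically equivalent to one of four explicit coverings. Thus the Dunfield–Thurston classification of free actions, known when the genus is large compared with the group, holds generically for $S_n$ and $A_n$ in a genus independent of $n$. We deduce the solution of the Borsuk–Ulam problem for almost all free actions of these groups, with orientable or non-orientable quotient. We also solve that problem for all but finitely many actions of any given finite group, and settle the example left open by Gonçalves, Guaschi and Laass.

## 1. Introduction

Let a finite group $G$ act freely on a closed connected surface $M$, with quotient $N$. The action has the *Borsuk–Ulam property* if every continuous map $M\to\mathbb R^2$ identifies two distinct points of some orbit. Gonçalves, Guaschi and Laass [GGL] decided this for cyclic $G$. They left open an example with $G=S_n$, and asked which groups admit actions with the property.

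An action is described by an epimorphism $\pi_1N\to G$. The underlying difficulty is that, for groups such as $S_n$, these epimorphisms have no known normal form.

### Previous results

*Classification.* Let $\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid\prod[a_i,b_i]\rangle$. The *Schur invariant* of $\rho:\Gamma_g\to G$ is the image of the fundamental class in $H_2(G)$.

- Livingston [Li] proved that it classifies epimorphisms after enough trivial handles are added.
- Dunfield and Thurston [DT] deduced that it classifies the $\mathrm{Aut}^+\Gamma_g$-orbits of epimorphisms once $g$ exceeds a non-explicit bound depending on $G$.
- Lubotzky [Lu] suggested, as the surface analogue of Wiegold's conjecture, that $g\ge3$ might suffice for simple $G$.
- Funar and Lochak [FL] disproved this by finding exceptional orbits in every genus.

I know of no earlier result describing a positive proportion of the epimorphisms onto $S_n$ or $A_n$ when $g$ is fixed and $n$ grows.

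*Maps to the plane.* Call a finite covering $M\to N$ *braided* if some continuous map $M\to\mathbb R^2$ is injective on every fibre. By Hansen [Ha], this holds exactly when the permutation monodromy lifts to the braid group. A free action has the Borsuk–Ulam property exactly when $M\to M/G$ is not braided.

For orientable $N$, regular solvable coverings are braided (Petersen [Pe]; see [Me]). So are coverings of a base whose genus is large compared with the degree (Funar–Pagotto [FP]). A preprint of Kolay [Ko] states that all coverings of orientable surfaces are braided, although [FP] lists cases as open. It also treats coverings of the Klein bottle. We do not use [Ko], and we claim no priority for braiding over orientable bases.

### New results

For $G=S_n$ or $A_n$, fix generators $s_1,s_2$ and put
$$J=\big((12),(34)\big)\ \text{ for }S_n,\qquad J=\big((12)(56),(34)(56)\big)\ \text{ for }A_n .$$
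Let $\rho_0:\Gamma_g\to G$ send $b_1,b_2$ to $s_1,s_2$ and all other generators to $1$. Let $\rho_1$ be the same, except that $(a_3,b_3)\mapsto J$. An epimorphism is *standard* if it lies in the $\mathrm{Aut}^+\Gamma_g$-orbit of $\rho_0$ or $\rho_1$.

**Theorem A.** *Fix $g\ge6$ if $G=S_n$, or $g\ge12$ if $G=A_n$. The orbits of $\rho_0$ and $\rho_1$ are distinct, and each contains a proportion $\frac12+O(n^{-1/3})$ of all epimorphisms $\Gamma_g\to G$.*

**Corollary.** *Fix $g\ge12$, and choose $\rho\in\mathrm{Hom}(\Gamma_g,S_n)$ uniformly.*

1. *With probability tending to $1$, the covering is trivial over a subsurface of genus $g-3$. It extends over a handlebody with probability tending to $\frac12$.*
2. *Let $M$ be its Galois closure, with group $G$. With probability tending to $1$, the $G$-equivariant orientation-preserving diffeomorphisms of $M$ induce a finite-index subgroup of $\mathrm{Sp}(H_1(M;\mathbb Z))^G$.*

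Part 1 is immediate from the normal forms. Part 2 follows from Looijenga's theorem [Lo, Theorem 1.1] that this conclusion holds whenever the covering is trivial over a genus two subsurface with connected boundary.

**Theorem B.** *Let $N$ be a closed surface, orientable or not, with $\chi(N)\le-23$, and let $\varepsilon\in H^1(N;\mathbb Z/2)$. All but a proportion $O(n^{-1/3})$ of the homomorphisms $\rho:\pi_1N\to S_n$ with sign character $\varepsilon$ have the following properties.*

1. *The image is $S_n$ or $A_n$, and the associated free action does not have the Borsuk–Ulam property.*
2. *The associated degree $n$ covering is braided if and only if $\varepsilon^2=0$.*

**Theorem C.** *Let a finite group $G$ act freely on a closed connected surface with quotient $N$. Consider the condition*

$(*)$ *$|G|\equiv2\pmod 4$, and the class $\varepsilon\in H^1(N;\mathbb Z/2)$ defined by the index two subgroup of $G$ satisfies $\varepsilon^2\neq0$.*

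*Condition $(*)$ implies the Borsuk–Ulam property. The converse holds when $\chi(N)\le -C(G)$, for a constant $C(G)$. In particular, $G$ has infinitely many inequivalent actions with the property if and only if $|G|\equiv2\pmod4$.*

For cyclic groups, $(*)$ is the criterion of [GGL].

**Proposition D.** *The action of $S_n$ on the surface $M_2$ of [GGL, §5] has the Borsuk–Ulam property for $n=3$, and does not have it for any $n\ge4$.*

These results fall short of a classification of all actions. Theorems A and B leave out small genus and a small exceptional set, and Theorem C leaves out finitely many actions of each group.

The main new tool is Lemma 4, which says that a random genus five surface can absorb a small change of monodromy in a neighbouring handle. Using Dehn twists for equidistribution is an idea from Goldman's ergodicity theorem [Go]. Powering a permutation down to a 3-cycle is a classical device. Lemma 1 is a surface version of the redundancy argument of Gilman [Gi].

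## 2. Blocks and moves

Write $[a,b]=aba^{-1}b^{-1}$, ${}^zx=zxz^{-1}$ and $t=(12)$. Permutations are composed from right to left.

A *handle* in a finite group is a pair $(a,b)$ of elements. We put $\bar a=ba^{-1}b^{-1}$, so that $[a,b]=a\bar a$. A *block* of genus $g$ is a sequence $B=(a_1,b_1)\cdots(a_g,b_g)$. Its *boundary* is $\partial B=\prod[a_i,b_i]$, and it is *closed* if $\partial B=1$. Its entries generate a subgroup $\langle B\rangle$.

A block is a homomorphism from a free group of rank $2g$. Write $B\sim B'$ if the two differ by an automorphism fixing the boundary word. These automorphisms are the mapping classes of the genus $g$ surface with one boundary component, and they induce all of $\mathrm{Aut}^+\Gamma_g$. So the classes of closed blocks are the orbits we want to describe. Equivalence preserves $\partial B$ and $\langle B\rangle$, and is compatible with concatenation.

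We use four moves. The first three are checked directly.

**(M1)** $(a,b)\sim(ab,b)\sim(a,ba)\sim(b^{-1},bab^{-1})$.

**(M2)** $BC\sim({}^{\partial B}C)\,B\sim C\,({}^{(\partial C)^{-1}}B)$. In particular, closed blocks commute with all blocks.

**(M3)** $(a,b)\,C\sim(a,u^eb)\,({}^{u^e}C)$, where $u=\bar a\,\partial C$ and $e\in\mathbb Z$.

**(M4)** Let $(a,b)$ be followed by $(x_1,y_1)\cdots(x_k,y_k)$. Put
$$C_i=[x_1,y_1]\cdots[x_i,y_i],\qquad x_i'={}^{C_{i-1}}x_i,\qquad y_i'=y_iC_{i-1}^{-1},\qquad X=x_k'\cdots x_1'.$$
Passing to the primed letters is a triangular change of free basis. We have $\bar x_i=y_i'(x_i')^{-1}(y_i')^{-1}$, and by induction $C_k=X\bar x_1\cdots\bar x_k$. With $u=\bar aX$, the boundary word is therefore $a\,u\,\bar x_1\cdots\bar x_k$. The substitution
$$a\mapsto a,\qquad b\mapsto u^eb,\qquad x_i'\mapsto{}^{u^e}x_i',\qquad y_i'\mapsto y_i'u^{-e}$$
fixes $u$ and every $\bar x_i$. Its inverse is given by $-e$, so it is an equivalence.

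Call a handle $(1,b)$ *free*, and call $(1,1)$ *trivial*. By (M1), $(b,1)\sim(1,b)$.

**Lemma 1.** *For every block $B$ and every $w\in\langle B\rangle$, we have $(1,b)B\sim(1,wb)B$.*

*Proof.* Move $(1,b)$ in front of a handle $(x,y)$ of $B$. By (M4) and (M1),
$$(1,b)(x,y)\sim(1,xb)(x,yx^{-1})\sim(1,xb)(x,y).$$
Applying this to $(xy,y)\sim(x,y)$ multiplies $b$ by $xy$ instead. These elements, over all handles of $B$, generate $\langle B\rangle$. ∎

Put $F_g=(1,s_1)(1,s_2)(1,1)^{g-2}$. The standard blocks are those equivalent to $F_g$ or $JF_{g-1}$. Lemma 1 gives the following test.

**(N)** Suppose a block generates $G$ and consists of free handles, at least two of them trivial, and possibly one copy of $J$. Then it is standard.

Indeed, turn two trivial handles into $(1,s_1)(1,s_2)$, and then make the other free handles trivial.

## 3. A random block absorbs handles

Throughout, $n$ is large. Let $D\subset\{1,\dots,n\}$ have at most two elements. Let $K=K_D\cong A_m$, with $m=n-|D|$, be the group of even permutations fixing $D$ pointwise. All $L^2$ norms refer to uniform probability measures.

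We use three published estimates.

- [LiS] $\sum_{1\ne\chi\in\mathrm{Irr}(A_m)}\chi(1)^{-2}\to0$.
- [Ba] Two random elements generate $A_m$ with probability $1-O(1/m)$.
- [LaS] Given $\delta>0$, for large $m$, every $\sigma\in S_m$ with at most $m^\alpha$ cycles satisfies $|\chi(\sigma)|\le\chi(1)^{\alpha+\delta}$ for all $\chi\in\mathrm{Irr}(S_m)$. This is uniform in $\alpha\in[0,1]$, by rounding $\alpha$ up to a finite grid.

By Frobenius' formula, the number of genus $r$ blocks in $K$ with boundary $c$ is $|K|^{2r-1}\sum_\chi\chi(c)\chi(1)^{1-2r}$. For $r\ge2$ this equals
$$(1+o(1))\,|K|^{2r-1}\quad\text{uniformly in }c\in K.\tag{1}$$

Let $U_D(c)$ denote a uniformly random genus five block in $K$ with boundary $c$, and put $U(c)=U_\emptyset(c)$. By (1), its first handle has density $1+o(1)$ with respect to the uniform measure. So $U_D(c)$ generates $K$ with probability $1-O(1/n)$.

Set $\theta=n^{-0.99}$. In a unitary representation of $K$, let $\Pi_y$ be the orthogonal projection onto the vectors fixed by $y$.

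**Lemma 2.** *In any unitary representation $\pi$ of $K$ without non-zero invariant vectors, $\|\mathbb E_{y\in K}\Pi_y\|\le\theta$. In particular, $\mathbb E_y\|\Pi_yv\|^2\le\theta\|v\|^2$.*

*Proof.* We have $\mathbb E\,\Pi_y=\mathbb E\,\pi(y^k)$, with $k$ uniform modulo $m!$. The law of $y^k$ is invariant under conjugation by $S_m$. Every non-trivial irreducible representation of $A_m$ occurs in a non-linear irreducible representation of $S_m$. There our operator is the scalar $\mathbb E\,\chi(y^k)/\chi(1)$.

Since $\chi(1)\ge m-1$, the bound of [LaS] gives
$$|\chi(\sigma)|/\chi(1)\le 2m^{\delta-1}\mathrm{cyc}(\sigma),$$
where $\mathrm{cyc}$ counts cycles. (When $\mathrm{cyc}(\sigma)>m^{1-\delta}$ this is trivial.)

The expected number of $\ell$-cycles of $y$ is at most $2/\ell$. Each splits into $\gcd(k,\ell)$ cycles of $y^k$, and $\mathbb E\gcd(k,\ell)$ is at most the number of divisors of $\ell$. Hence $\mathbb E\,\mathrm{cyc}(y^k)\le2(1+\log m)^2$. Take $\delta=0.005$. ∎

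For a genus five block $R$, let $X(R)=x_4'x_3'x_2'x_1'$, as in (M4).

**Lemma 3.** *Let $R=U_D(c)$. Let $f(R)$ be a function with $|f|\le1$ that is invariant under (M1) in each handle. If $\phi:K\to\mathbb R$ has mean zero, then*
$$\big|\mathbb E\,f(R)\phi(X(R))\big|=O\big(\theta^{7/2}\|\phi\|_2\big).$$

*Proof.* **One handle.** Let $P_1$ and $P_2$ average functions on $K^2$ over the powers of $(x,y)\mapsto(xy,y)$ and of $(x,y)\mapsto(x,yx)$, respectively. Let $P$ average over the finite group generated by both maps. These operators are orthogonal projections, and $P=PP_1=PP_2P_1$.

Let $(\pi,V)$ have no non-zero invariant vectors, and let $v\in V$. Put $F(x,y)=\pi(x)v$ and $\Psi(y)=\Pi_yv$. Then
$$P_1F(x,y)=\pi(x)\Psi(y),\qquad P_2P_1F(x,y)=\pi(x)\,\mathbb E_l\Psi(yx^l).$$
By Lemma 2, $\|\Psi\|_2^2\le\theta\|v\|^2$, and the mean $\bar\Psi$ has norm at most $\theta\|v\|$. Apply Lemma 2 again, now to $\Psi-\bar\Psi$, with $K$ acting by right translation on mean-zero functions $K\to V$. This gives
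$$\|PF\|_2^2\le\|\bar\Psi\|^2+\theta\|\Psi-\bar\Psi\|_2^2\le2\theta^2\|v\|^2.\tag{2}$$

**Four independent handles.** Let $\Phi$ be the result of applying $P$ to $\phi(X)$ in each of the first four handles. We first estimate $\Phi$ when these handles are independent and uniform.

The conjugated handles $H_i={}^{C_{i-1}}(x_i,y_i)$ are then also independent and uniform. The moves fix every $C_i$, so they act separately on the $H_i$, by the same formulas.

Take $\pi$ to be right translation on mean-zero functions on $K$. Then
$$\phi(X)=\big(\pi(x_3')\pi(x_2')\pi(x_1')\phi\big)(x_4').$$
Averaging in $H_1,H_2,H_3$ gives $\psi(x_4')$, where $\psi$ is a mean-zero function depending on those three handles. Three applications of (2) give $\mathbb E\|\psi\|_2^2\le(2\theta^2)^3\|\phi\|_2^2$.

Writing $H_4=(x,y)$, the operator $P_1$ sends $\psi(x)$ to $(\Pi_y\psi)(x)$. One more application of Lemma 2 therefore gives
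$$\|\Phi\|_2^2\le8\theta^7\|\phi\|_2^2.$$

**The boundary condition.** Let $\nu(w)=\#\{(x,y)\in K^2:[x,y]=w\}/|K|$. By Frobenius' formula, $\|\nu\|_2^2=\sum_\chi\chi(1)^{-2}=O(1)$.

By (1), the first four handles of $R$ have density $(1+o(1))\,\nu(C_4^{-1}c)$ with respect to the uniform measure. This density has bounded $L^2$ norm, because (1) also shows that $C_4$ is nearly uniform for independent handles. Invariance of $f$ and the Cauchy–Schwarz inequality now give
$$|\mathbb E\,f\phi(X)|=|\mathbb E\,f\Phi|\le\mathbb E|\Phi|=O(\|\Phi\|_2).\qquad∎$$

For random blocks, let $d(B,B')$ be the total variation distance between the laws of their equivalence classes. Uniform bounds on $d$ persist under concatenation with fixed blocks and under taking mixtures.

**Lemma 4.** *Let $a,b\in S_n$ and $c\in K$. Let $\tau$ be a 3-cycle such that $\tau$ and $\bar a^{-1}\tau\bar a$ lie in $K$. Put $c'=\tau\,\bar a^{-1}\tau^{-1}\bar a\,c$, so that $[a,b]c=[a,\tau b]c'$. Then, uniformly in these data,*
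$$d\big((a,b)\,U_D(c),\ (a,\tau b)\,U_D(c')\big)=O(n^{-4/3}).$$

*Proof.* Let $\mathcal E$ be the set of permutations $\tau v$, where $v$ is disjoint from $\tau$ and has order prime to $3$. We show that conditioning either block on $u\in\mathcal E$ barely changes the law of its class, and that the two conditioned laws are equal.

**The density $p$ of $\mathcal E$ in $\bar aK$ is $\gg n^{-4}$.** The coset consists of the permutations that have the parity of $\bar a$ and agree with $\bar a$ on $D$. By hypothesis, the support of $\tau$ avoids $D\cup\bar aD$.

Remove that support, and remove the cycles of $\bar a$ contained in $D$, which have length at most two. There remain $q$ points and $j\le2$ prescribed values, forming disjoint paths, with $q-j=m-3$. Complete these paths to one $\ell$-cycle and fix the other points. We can choose $\ell\in\{q-3,\dots,q\}$ of the required parity and prime to $3$. The number of completions is at least
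$$\binom{q-4}{q-\ell}(\ell-j-1)!\gg(q-j-1)!=(m-4)!\gg n^{-4}|K|.$$

**Conditioning.** Let $E$ be the event that $u=\bar aX(R)$ lies in $\mathcal E$. Apply Lemma 3 to $\phi(x)=p^{-1}\mathbf 1_{\mathcal E}(\bar ax)-1$, for which $\|\phi\|_2=O(n^2)$. Take $f$ to be the indicator that $(a,b)R$ lies in a given set of classes. Since $\theta^{7/2}n^2\le n^{-4/3}$, we get
$$p^{-1}\mathbb E(f\mathbf 1_E)=\mathbb Ef+O(n^{-4/3}).$$
Dividing by the same estimate for $f=1$ gives $\mathbb E(f\mid E)=\mathbb Ef+O(n^{-4/3})$.

The same argument applies to $(a,\tau b)$. Its coset is $\tau\bar a\tau^{-1}K=\bar aK$, so the density $p$ is unchanged.

**The conditioned laws agree.** Choose $e\equiv1\pmod3$ divisible by the prime-to-$3$ part of $n!$. Then $u^e=\tau$ for all $u\in\mathcal E$.

Move (M4), with $k=4$ and this $e$, preserves $u$. When $u\in\mathcal E$, it replaces $b$ by $\tau b$, and it only multiplies or conjugates the primed letters by $\tau^{\pm1}\in K$. The inverse move does the same with $\tau^{-1}$. So (M4) is a class-preserving bijection between the two conditioned sample spaces, both of which carry the uniform measure. ∎

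From now on, $B\approx B'$ means $d(B,B')=O(n^{-1/3})$. "With high probability" means with probability $1-O(n^{-1/3})$. Constants may depend on the genus.

**Lemma 5 (absorption).** *Let $a,c\in A_n$ and $b\in S_n$, and let $b_0\in\{1,t\}$ have the parity of $b$. Then*
$$(a,b)\,U(c)\approx(1,b_0)\,U([a,b]c).$$

*Proof.* By (M1), replace $(a,b)$ by $(b^{-1},bab^{-1})$. Its second entry is even, so at most $n$ applications of Lemma 4 with $D=\emptyset$ change it to $(b^{-1},1)\sim(1,b^{-1})$. At most $n$ more change this to $(1,b_0)$. The total boundary is preserved throughout, and the total error is $O(n^{-1/3})$. ∎

**Lemma 6.** *Fix $g\ge6$. Let $B$ be uniform among the genus $g$ blocks in $S_n$ with boundary $c\in A_n$ and with prescribed parities of all entries. Then*
$$B\approx(1,t^i)(1,1)^{g-6}\,U(c),$$
*where $i=0$ if all entries are even, and $i=1$ otherwise.*

*Proof.* The mapping class group is transitive on non-zero classes in first cohomology mod $2$. After applying a fixed mapping class, all entries except possibly $b_1$ are therefore even.

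Condition on the first $g-5$ handles. The last five are then uniform among blocks in $A_n$ with a given boundary. Absorb the adjacent handle by Lemma 5, move the resulting closed handle aside, and repeat. ∎

## 4. Proof of Theorem A

We use the following theorem of Gabai and Kazez [GK]; see [Bu] for this formulation. Fix a closed oriented surface, a degree, and a positive number of branch points. Then the space of connected simply branched coverings that factor through no non-trivial unbranched covering is connected. In particular, any two such coverings differ by an orientation-preserving homeomorphism of the base.

**Proposition 7.** *Let $m\ge5$, and let $R$ be a closed block of genus $h\ge3$ in $S_m$ with $\langle R\rangle\supseteq A_m$. Then $(1,t)R$ is standard for $S_m$.*

*Proof.* Pass to $(t,1)R$, and cut the surface along the first generator. Cap the two new boundary circles with discs, each containing one simple branch point. We obtain a simply branched covering of a genus $h$ surface, with monodromy group $S_m$. Since $S_m$ is primitive and the covering is branched, it factors through no non-trivial unbranched covering.

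The same construction applies to $(t,1)F_h$. By [GK], a homeomorphism of the base carries one branched covering to the other. After an isotopy, it preserves the pair of discs and respects the identification of their boundaries. It thus induces a homeomorphism of the genus $h+1$ surface, after which the two unbranched coverings agree away from the cutting curve.

Conjugation of an epimorphism is induced by an inner automorphism of the surface group. Hence
$$(t,1)R\sim(t,z)F_h$$
for some $z$. The surface relation forces $z$ to commute with $t$.

Let $x$ commute with $t$. By Lemma 1, turn a trivial handle of $F_h$ into $(x,1)$. Apply (M4) with $k=1$ and $e=2$, so that $u=tx$ and $u^2=x^2$. This gives
$$(t,z)(x,1)\sim(t,x^2z)(x,x^{-2})\sim(t,x^2z)(x,1).$$
Then make the auxiliary handle trivial again. We also have $(t,z)\sim(t,zt)$.

The centraliser of $t$ is $\langle t\rangle\times S_{m-2}$, and its squares generate $A_{m-2}$. So we can reduce $z$ to $1$ or $(34)$. In the second case the block is $JF_h$. In the first, it is equivalent to $F_{h+1}$ by Lemma 1. ∎

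The group $A_n$ has no transpositions. We handle it by moving most of the block into a subgroup isomorphic to $S_{n-2}$.

**Proposition 8.** *For fixed $g\ge12$, the block $(1,1)^{g-5}U(1)$ is standard for $A_n$ with high probability.*

*Proof.* Let $R=U(1)$. Independently, choose a uniformly random two-element set $D$ and then a block $V=U_D(1)$. Five applications of Lemma 5, conditional on $V$, give
$$(1,1)^5R\approx VR\sim RV.$$
So it suffices to treat $(1,1)^{g-10}RV$. We may condition on an $R$ that generates $A_n$. Put $D'=\{5,6\}$ and $K'=K_{D'}$.

**Step 1: move $R$ into $K'$.** Any even permutation can be brought into $K'$ by left multiplication by at most two 3-cycles. Do this to the second entry of the last handle of $R$. Apply $(a,b)\sim(b^{-1},bab^{-1})$, and do it again. That handle now lies in $K'$.

Move it to the front of $R$ by the second form of (M2). This conjugates the other four handles by an element of $K'$. After five such rounds, $R$ has become a block $R'$ in $K'$.

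The recipe uses at most twenty 3-cycles $\tau$, and it depends only on $R$. Let $Z$ be the union of $D'$ and the supports of all the elements $\tau$ and $\bar a^{-1}\tau\bar a$ that occur. Then $|Z|\le122$, so $D\cap Z=\emptyset$ with probability $1-O(1/n)$.

For such $D$, Lemma 4 applies at every step. Therefore
$$RV\approx R'C,\qquad\text{where } C=U_D(c),\quad c=(\partial R')^{-1}.$$
The formula for $c'$ in Lemma 4 shows that $c$ is supported in $Z$. Also $c\in K'$, so $c$ fixes $D\cup D'$. With high probability, $R'C$ generates $A_n$ and $C$ generates $K_D$. Assume both.

**Step 2: move $C$ into $K'$.** Choose a 127-cycle $z$, disjoint from $c$, with $z(D)=D'$. The order $e$ of $c$ is prime to $127$, so $z=w^e$ for some power $w$ of $z$.

By Lemma 1, turn one trivial handle into $(w^{-1},1)$, and place it in front of $C$. In (M3) we then have $u=wc$ and $u^e=z$. Hence
$$(w^{-1},1)\,C\sim(w^{-1},z)\,({}^zC)\sim(w^{-1},1)\,({}^zC).$$
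Now $Q=R'\,({}^zC)$ is a closed block generating $K'$.

**Step 3.** Turn a second trivial handle into $(1,\hat t)$, where $\hat t=(12)(56)$. Restriction to the complement of $D'$ identifies $\langle K',\hat t\rangle$ with $S_{n-2}$. It sends $(12)(56)$ to $(12)$ and $(34)(56)$ to $(34)$.

Apply Proposition 7 to $(1,\hat t)Q$ inside this subgroup. The whole block then consists of free handles, at least two of them trivial, and possibly one copy of $J$. It still generates $A_n$, so it is standard by (N). ∎

*Proof of Theorem A.* Fix the parities of the generators. By Lemma 6 and Propositions 7 and 8, a random closed block is standard with high probability. It is standard for $A_n$ if all entries are even, and for $S_n$ otherwise.

It remains to compare the two orbits. Lift the entries of a closed block to a Schur double cover of $S_n$. The product of commutators is then $\pm1$. This sign is invariant under equivalence and multiplicative under concatenation of closed blocks.

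Lifts of disjoint transpositions anticommute. So the sign is $+1$ on free handles and $-1$ on both versions of $J$, and the two orbits are distinct.

Finally, take the even version of $J$. Lemma 5 gives $J\,U(1)\approx(1,1)\,U(1)$. Hence the sign of $U(1)$ takes each value with probability $\frac12+O(n^{-1/3})$. ∎

## 5. Proof of Theorem B

We need four elementary facts about coverings of closed surfaces.

**(B1)** *Disjoint unions, pullbacks and composites of braided coverings are braided.* For a composite, add a small multiple of the upper map to the pullback of the lower map. Also, by Hansen's criterion, a monodromy that factors through a free product lifts to the braid group if the action of each factor does.

**(B2)** *A double covering with class $x\in H^1(N;\mathbb Z/2)$ is braided if and only if $x^2=0$.* The two-strand braid group is $\mathbb Z$. The class $x$ lifts to $\mathbb Z$ exactly when its integral Bockstein vanishes, and on a closed surface this is equivalent to $x^2=0$.

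**(B3)** *Every covering of a torus is braided.* A connected one is a composite of cyclic coverings of tori. Each of these is pulled back from a covering of the circle.

**(B4)** *Every connected regular $(\mathbb Z/2)^2$-covering is braided.* Squaring is a linear map from its two-dimensional space of characters to $H^2(N;\mathbb Z/2)=\mathbb Z/2$. So one intermediate double covering has $x^2=0$. The class of the remaining double covering is pulled back from $N$ along a degree two map, so its square also vanishes. Apply (B2) and (B1).

A standard epimorphism factors through $\mathbb Z^2*\mathbb Z*\mathbb Z$. Thus Theorem A, (B1) and (B3) prove Theorem B for orientable $N$.

Now let $N$ be non-orientable. Its group has the single relator
$$\gamma_1^2\cdots\gamma_j^2\prod_{i=1}^g[a_i,b_i],\qquad j\in\{1,2\},\quad g\ge12.$$
Here $\varepsilon^2=\sum\varepsilon(\gamma_i)$. The conclusions of Theorem B are invariant under automorphisms of $\pi_1N$, and we need one more such automorphism.

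**Lemma 9.** *Let $\gamma\in S_n$, and let $\gamma_0\in\{1,t\}$ have the same parity. There are even permutations $a,b,a',b'$ such that $(\gamma,a,b)$ and $(\gamma_0,a',b')$ differ by a free group automorphism fixing the word $\gamma^2[a,b]$.*

*Proof.* In the free group on $x,y,z$, the elements
$$\gamma=xyz,\qquad a=\gamma^{-1}(yz)^{-1}\gamma,\qquad b=\gamma^{-1}(xy)\gamma$$
form a basis, and $\gamma^2[a,b]=x^2y^2z^2$. The automorphism $(x,y,z)\mapsto(x^2yx^{-2},x,z)$ fixes this word and sends $\gamma$ to $\gamma[\gamma a,b]$. It also preserves the condition that $a$ and $b$ are even, since this says that $x,y,z$ have the same parity.

By Bertram [Be], every even permutation is a product of two $\ell$-cycles when $3n/4\le\ell\le n$. Take an odd $\ell\le n-2$ in this range, and write $\gamma^{-1}\gamma_0=\beta b^{-1}$ with $\ell$-cycles $\beta$ and $b$. Since $b$ has two fixed points, $\beta=vbv^{-1}$ for some $v$ with the parity of $\gamma$. Put $a=\gamma^{-1}v$. Then $\gamma[\gamma a,b]=\gamma_0$. ∎

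Condition on the images of the $\gamma_i$. By Lemma 6, we may replace the remaining block by $(1,t^i)(1,1)^{g-6}U(c)$.

Use Lemma 5 in reverse to replace a trivial handle by the handle $(a,b)$ that Lemma 9 provides for $\gamma_j$. Move the closed handles aside, apply the automorphism of Lemma 9, and absorb $(a',b')$ by Lemma 5. Now $\gamma_j\in\{1,t\}$.

If $j=2$, the automorphism $(\gamma_1,\gamma_2)\mapsto(\gamma_2,\gamma_2^{-2}\gamma_1\gamma_2^2)$ now interchanges the two values, and we repeat the procedure.

At this point every $\gamma_i$ lies in $\{1,t\}$, and the block is $(1,t^i)(1,1)^{g-6}U(1)$. By Propositions 7 and 8 it is standard with high probability. In particular, the image contains $A_n$.

**Case $\varepsilon^2=0$.** Either all the $\gamma_i$ are $1$, or $\gamma_1=\gamma_2=t$. In the second case, send $\gamma_1,\gamma_2$ to a generator of $\mathbb Z$ and its inverse. In both cases $\rho$ factors through a free product of free abelian groups of rank at most two. Every associated covering is therefore braided.

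**Case $\varepsilon^2\ne0$.** The degree $n$ covering is not braided, because the exponent sum of a braid lift would lift $\varepsilon$ to $\mathbb Z$.

For the regular covering, turn a trivial handle into $(1,(12)(34))$. Together with the $\gamma_i$, this handle defines a closed surface group mapping onto $\langle(12),(34)\rangle\cong(\mathbb Z/2)^2$. So $\rho$ factors through the free product of that surface group with $\mathbb Z^2*\mathbb Z*\mathbb Z$. The regular action of the image of $\rho$ restricts to a union of regular actions of $(\mathbb Z/2)^2$. By (B1), (B3) and (B4), the regular covering is braided. ∎

## 6. Proof of Theorem C

This section uses the stabilisation idea of [DT] and [FP]. Let $M$ be the surface on which $G$ acts.

**Step 1: involutions.** For an involution $s\in G$, let $x_s$ be the class of the double covering $M\to M/\langle s\rangle$. We claim that $x_s^2\ne0$ if and only if $(*)$ holds.

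If $|G|\equiv2\pmod4$, then $x_s$ is the pullback of $\varepsilon$ along a covering of odd degree. Such a covering induces an isomorphism on $H^2(-;\mathbb Z/2)$.

If $4$ divides $|G|$, then $s$ lies in a subgroup $H$ of order four. For both groups of order four, the restriction $H^2(H;\mathbb Z/2)\to H^2(\langle s\rangle;\mathbb Z/2)$ is onto. So $x_s^2$ is pulled back along the degree two map $M/\langle s\rangle\to M/H$, and it vanishes. This proves the claim.

By (B2), condition $(*)$ therefore implies the Borsuk–Ulam property. From now on, assume that $(*)$ fails.

**Step 2: lifting modulo commutators of pure braids.** By Step 1 and (B2), each involution $s$ admits a map $\omega_s:M\to S^1$ with $\omega_s(sx)=-\omega_s(x)$. For the other elements $k\ne1$, choose constants $\omega_k=\pm1$ with $\omega_{k^{-1}}=-\omega_k$.

Let $T$ be the torus of families $(w_{g,h})_{g\ne h\in G}$ in $S^1$ with $w_{h,g}=-w_{g,h}$. Let $G$ act by $(kw)_{g,h}=w_{gk,hk}$. Then
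$$x\mapsto\big(\omega_{hg^{-1}}(gx)\big)_{g\neq h}$$
is an equivariant map $M\to T$.

The space of configurations $(z_g)_{g\in G}$ of distinct points in the plane also maps equivariantly to $T$, by taking the directions of the vectors $z_g-z_h$. On fundamental groups, this map is the abelianisation of the pure braid group $\mathcal P$. So the Borel construction of $T$ has fundamental group $\mathcal B_G/[\mathcal P,\mathcal P]$, where $\mathcal B_G$ is the preimage of $G$ in the braid group.

The map $M\to T$ lifts the monodromy to this quotient. Thus the generators of $\pi_1N$ lift to braids for which the relator is a product of finitely many commutators of pure braids. If we add that many trivial handles, we can lift them to pure braids so as to cancel these commutators. The resulting covering is braided.

**Step 3: finding trivial handles.** Consider a block of genus $k\ge|G|$, with the notation of (M4). Two of the $k+1$ products $x_i'\cdots x_1'$, $0\le i\le k$, coincide. So some product $x_j'\cdots x_{i+1}'$ equals $1$.

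The loops $x_k',\dots,x_1',\bar x_1,\dots,\bar x_k$ arise by Hurwitz moves from the standard boundary loops of the surface cut along the $x_i$. A consecutive product of them is thus represented by a simple closed curve. Our curve is non-zero in homology, hence non-separating. A mapping class makes it the first generator of a handle, and that handle is then free.

By repeating this, a block of genus at least $2|G|$ acquires $|G|+1$ free handles. Two of them are equal, and Lemma 1 makes one of these trivial.

Every epimorphism is therefore equivalent to a *core*, with at most two crosscaps and fewer than $2|G|$ handles, together with trivial handles. The core is still onto $G$ and still fails $(*)$. There are finitely many cores, and by Step 2 each needs only finitely many trivial handles to become braided. This yields $C(G)$.

For the last assertion, there are only finitely many actions with $\chi(N)>-C(G)$. Conversely, if $|G|\equiv2\pmod4$, take one crosscap mapped to an involution and any number of free handles that together generate $G$. All these actions satisfy $(*)$. ∎

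## 7. Proof of Proposition D

The action is defined by the epimorphism $\langle\gamma,a,b\mid\gamma^2[a,b]\rangle\to S_n$ with $\gamma\mapsto t$ and $a,b\mapsto s^{-1}$, where $s=(1\,2\cdots n)$. For $n=3$, condition $(*)$ holds. Let $n\ge4$. By (M1), we may replace the handle by $(s,1)$. We must lift this homomorphism to braids whose strands are indexed by $S_n$, on which the group acts by left multiplication.

**Reduction.** Put $Y_k=\{x\in S_n:x(n)=k\}$, with indices mod $n$. Then $sY_k=Y_{k+1}$. The involution $t$ acts freely, interchanges $Y_1$ and $Y_2$, and preserves the other $Y_k$.

Place the sets $Y_k$ in small disjoint discs $D_k$, so that rotation through $2\pi/n$ permutes the discs and induces $s$. Let $r$ be the rotation braid, and let $\varphi$ be conjugation by $r$.

Let $E_k$ be a thin neighbourhood of the convex hull of $D_k\cup D_{k+1}$, and let $T_k$ be the full twist on $E_k$. Then $\varphi(T_k)=T_{k+1}$. Each $T_k$ commutes with the group $\mathcal A$ of pure braids supported in $\bigcup D_i$.

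It suffices to find a braid $\tilde\gamma$ inducing $t$ such that
$$\tilde\gamma^2=T_1T_3^{-1}\,v\,\varphi(v)^{-1}\qquad\text{for some }v\in\mathcal A.\tag{3}$$
Indeed, put $\alpha=T_3r$ and $\beta=T_1T_2v$, which induce $s$ and $1$. Then $\alpha\beta\alpha^{-1}=T_3T_2\varphi(v)$, and (3) gives $\tilde\gamma^2[\alpha,\beta]=1$.

If $t$ preserves the set of marked points in a disc, then the full twist on that disc has a square root inducing $t$. It is the half-turn in coordinates in which $x$ and $tx$ are antipodal. Let $\Theta_k$ be the full twist on $D_k$.

**Even $n$.** Let $\tilde\gamma$ be the product of such half-turns on the disjoint discs $E_1,E_3,D_5,\dots,D_n$, with alternating signs. Then (3) holds with $v=\Theta_5\Theta_7\cdots\Theta_{n-1}$.

**Odd $n$.** Join the pairs $\{x,tx\}$ in $D_5$ by disjoint arcs. Let $\sigma$ be the product of the half-twists along these arcs, and put $w=\sigma^2$.

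Rotate the arcs back to $D_3$. There they join the pairs $\{x,t'x\}$, where $t'=s^{-2}ts^2=(n-1\;\,n)$. Since $t'\ne t$ commutes with $t$, the involution $t$ permutes these pairs freely. We can therefore choose a half-turn $h$ on $E_3$ that induces $t$, permutes the arcs, and satisfies $h^2=T_3^{-1}$.

Let $\mu$ be the product of the full twists along one arc from each $h$-orbit. Then $(h\mu)^2=T_3^{-1}\varphi^{-2}(w)$.

Let $\tilde\gamma$ be the product of a positive half-turn on $E_1$, the braid $h\mu$ on $E_3$, the braid $\sigma^{-1}$ on $D_5$, and half-turns on $D_6,\dots,D_n$ with signs $+,-,+,-,\dots$. Then (3) holds with
$$v=\varphi^{-2}(w)\,\varphi^{-1}(w)\,\Theta_6\Theta_8\cdots\Theta_{n-1}.\qquad∎$$
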